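\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{{\mathbb C}}
\newcommand\KK{{\mathbb K}}
\newcommand\TT{{\mathbb T}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\OOO{{\mathcal O}}
\newcommand\PPP{{\mathcal P}}
\newcommand\DDD{{\mathcal D}}
\newcommand\RRR{{\mathcal R}}
\newcommand\bangle[1]{\langle #1 \rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
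\DeclareMathOperator{\ddiv}{div}

\begin{document}
\title[Minimal log discrepancies in complexity two]{The ascending chain condition for minimal log discrepancies in complexity two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Shokurov's ACC conjecture for minimal log discrepancies, in every dimension, for log canonical pairs with a torus action of complexity at most two. The main step shows that near any valuation the discrepancies are bounded by a linear form with bounded coefficients. As an application, non-canonical singularities of complexity at most two are separated from the canonical ones by a gap depending only on the dimension.
\end{abstract}
\maketitle

\section{Introduction}

This article is about the numbers that occur as minimal log discrepancies of varieties with torus action. For a log canonical pair $(X,\Delta)$ and a possibly non-closed point $\eta\in X$, the \emph{minimal log discrepancy} $\mld_\eta(X,\Delta)$ is the smallest log discrepancy of a prime divisor over $X$ with center $\overline\eta$. Shokurov's \emph{ACC conjecture} says that these numbers satisfy the ascending chain condition if the dimension is fixed and the coefficients of $\Delta$ lie in a set satisfying the descending chain condition. Together with lower semicontinuity, for which proofs have recently been announced~\cite{La,Liu}, it implies termination of flips~\cite{Sh}.

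The guiding case is that of toric varieties. Here log discrepancies are the values of a piecewise linear function at lattice points, and the conjecture was proved by Borisov~\cite{Bo} and Ambro~\cite{Am06}. The \emph{anticanonical complex} carries the lattice point description over to varieties with a torus action of complexity one~\cite{BHHN}, where the \emph{complexity} is the codimension of the general orbit. Hische and Wrobel~\cite{HW} extended it to a class of varieties of higher complexity, including the general arrangement varieties of~\cite{HHW}. For the latter, Meier~\cite{Me} bounded the minimal log discrepancies from above. The anticanonical complex describes one variety at a time. It sits in a space of unbounded dimension, and its lattice points are confined to a tropical variety, so the toric proof of the ascending chain condition does not carry over.

Our main result settles the conjecture up to complexity two. There is no assumption on the quotient or on the Cox ring.

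\begin{theorem}\label{thm:main}
Fix $n\ge1$ and a set $I\subseteq[0,1]$ satisfying the descending chain condition. Consider all $n$-dimensional complex log canonical pairs $(X,\Delta)$ with coefficients in $I$ such that $X$ has a torus action of complexity at most two leaving $\Delta$ invariant. Let $\mathcal M$ be the set of all $\mld_\eta(X,\Delta)$, where $\eta\in X$.
\begin{enumerate}
\item The set $\mathcal M$ satisfies the ascending chain condition.
\item If $I$ is finite, then every accumulation point of $\mathcal M$ is a rational linear combination of $1$ and the elements of $I$.
\end{enumerate}
\end{theorem}

Outside the toric setting, the conjecture is known for surfaces by work of Alexeev~\cite{Al} and Shokurov, for terminal threefolds~\cite{HLL} and for smooth threefolds~\cite{Ka23}. Results in arbitrary dimension cover exceptional singularities~\cite{HLS}, quotient singularities without boundary~\cite{NS}, values near zero in regularity one~\cite{Mo} and bounded pairs~\cite{CL}.

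A first consequence of Theorem~\ref{thm:main} is a gap theorem. For threefolds, with or without torus action, such a gap was found by Jiang~\cite{Ji}.

\begin{corollary}\label{cor:gap}
For every $n$ there is a $\delta>0$ such that every non-canonical $\QQ$-Gorenstein variety of dimension $n$ with a torus action of complexity at most two has an exceptional divisor of log discrepancy at most $1-\delta$.
\end{corollary}

For a variety in this class with an anticanonical complex $\mathcal A$, this says that if $\mathcal A$ has a non-zero interior lattice point, then $(1-\delta)\mathcal A$ already contains one.

Our substitute for a cell of the anticanonical complex is the \emph{linear model} of a valuation; see Definition~\ref{def:model}. It consists of a point in a space of bounded dimension and linear forms with bounded coefficients, which estimate the discrepancies of a family of related valuations. Theorem~\ref{thm:model} provides linear models in complexity two, and Theorem~\ref{thm:main} then follows by Diophantine approximation, as in the toric case.

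We first construct linear models on local complete intersections. This rests on a bound for contact orders of the kind conjectured by Musta\c t\u a and Nakamura~\cite{MN}; see Proposition~\ref{prop:bound}. Complexity two is not confined to this class, even up to covers and crepant modifications: the affine cone over the Grassmannian $G(2,5)$ is a factorial terminal singularity of complexity two with simply connected link, and it is not a complete intersection. We therefore split an invariant valuation into boundedly many one-parameter subgroups and a remainder. Each piece lives on a local complete intersection. We perturb the pieces separately and then add them up again by letting two points of a formal disc collide; see Proposition~\ref{prop:add}.

The complete intersection step alone has the following by-product, where no invariance of the boundary is required.

\begin{corollary}\label{cor:ci}
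The assertions of Theorem~\ref{thm:main} also hold for log canonical pairs on threefolds, and for log canonical pairs on $n$-dimensional log terminal Mori dream spaces with a complete intersection Cox ring. The latter include the log terminal general arrangement varieties of any complexity.
\end{corollary}

The conjecture in general remains open. Complexity two enters twice, in Lemma~\ref{lem:surface} on surfaces and in Construction~\ref{constr:ambient} through Reid's description of terminal threefold points. We have no replacement for either in higher complexity. Lower semicontinuity of minimal log discrepancies is not used.

\tableofcontents

\section{Valuations and arcs}

In this section we fix the language and provide two ways of moving valuations: to closed points, and between a complete intersection and its ambient space. We work over $\CC$. Inequalities between vectors are meant componentwise, and $|x|$ is the sum of the absolute values of the entries of $x$.

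A \emph{valuation} of a function field $L$ is a function $v=c\ord_E$, where $c\in\QQ_{\ge0}$ and $E$ is a prime divisor on a normal model. We call it \emph{integral} if its values are integers. Centers are regarded as closed subvarieties. For a rational top form $\omega\ne0$ set
$$A_\omega(v):=c\,(1+\ord_E\omega).$$
This number does not change when $v$ is extended to a finite extension of $L$.

Let $g$ be an automorphism of $L$ of finite order $q$. We say that $v$ is \emph{of type $g$} if
$$g^*\varphi=e^{2\pi i\,v(\varphi)}\varphi$$
holds for every eigenfunction $\varphi\in L^*$ of $g$. Equivalently, $v$ is integral on $L^g$ and the equation holds for one function $\psi$ of eigenvalue $e^{2\pi i/q}$. The center of such a valuation on any model with $g$-action is fixed pointwise by $g$. If a finite group $G$ acts on $L$ and $v$ is integral on $L^G$, then $v$ is of type $g$ for some $g\in G$, namely for the element of the inertia group corresponding to the character $e^{2\pi i\,v}$.

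\begin{construction}\label{constr:retr}
Let $g$ be an automorphism of order $q$ of a normal affine variety~$X$. Fix finitely many rational eigenfunctions, including $\psi$, and an eigenform $\omega$. Their $q$-th powers descend to $X/g$. Choose a resolution $Y\to X/g$ and a simple normal crossing divisor $D\subseteq Y$ containing their divisors and the exceptional locus.

Let $v$ be of type $g$ and centered on $X$, and let $n_E\in\ZZ_{\ge0}$ be its values on the components $E$ of $D$. Take the monomial valuation with weights $n_E$ at the smallest stratum containing the center of $v$ and extend it to $\CC(X)$. The result $v^\flat$ is the \emph{retraction} of $v$. It agrees with $v$ on the given functions and hence is of type $g$. Its center contains that of $v$, and
$$A_\omega(v^\flat)=\sum n_EA_\omega(\ord_E)\le A_\omega(v).$$
\end{construction}

\begin{lemma}\label{lem:point}
In Construction~\ref{constr:retr}, let $Z\subseteq X$ be a subvariety fixed pointwise by $g$ and let $o\in Z$ be general. For $a\in\RR$ and any prescribed values on the given functions, the following are equivalent.
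\begin{enumerate}
\item A valuation of type $g$ with center $Z$ and $A_\omega\le a$ takes these values.
\item A valuation of type $g$ with center $o$ and $A_\omega\le a+\dim Z$ takes these values.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue as in~\cite[Prop.~2.1]{Am99}. Add eigenfunctions generating the ideal of $Z$ to the given ones. Then the preimage of $Z/g$ in $Y$ is a union of strata, and each of these is smooth over $Z$ along its possibly empty fiber over $o$. Extend local coordinates of $Z$ at $o$ to invariant functions on $X$. Along these fibers they form part of a coordinate system together with the equations of $D$. Given a valuation as in~(1), take its retraction and give these functions weight one; this yields~(2). A valuation $v$ as in~(2) is at least one on each of these functions. Hence $A_\omega(v)\ge A_\omega(v^\flat)+\dim Z$, and $v^\flat$ has center $Z$.
\end{proof}

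The next lemma is a version of a standard argument for inversion of adjunction: high contact with a subvariety forces a valuation onto its proper transform. Compare~\cite{EMY,NS,GNS}.

\begin{lemma}\label{lem:restrict}
Let $g$ be an automorphism of finite order of a normal affine variety $V$, and let $\delta\in\OOO(V)$ be an eigenfunction such that $V_\delta$ is smooth. Let $\Omega$ be an eigenform generating the canonical sheaf of $V_\delta$. Let $h_1,\ldots,h_e\in\OOO(V_\delta)$ be eigenfunctions generating the ideal of a subvariety $W\subseteq V_\delta$ of codimension $e$. Assume that
\begin{itemize}
\item $g$ has the same order on $W$ as on $V$,
\item $(V_\delta,\sum\ddiv h_i)$ is log canonical and all its log canonical centers contain $W$.
\end{itemize}
Let $\omega$ be the residue of $\Omega/h_1\cdots h_e$ on $W$ and set $a(v):=A_\Omega(v)-\sum v(h_i)$. Fix finitely many rational eigenfunctions $\varphi_j$ on $V$ that are units at the generic point of~$W$. Then the following holds for valuations of type $g$.
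\begin{enumerate}
\item For every $w$ centered on $\overline W\subseteq V$ and every $m$, there is a $v$ whose center on $V$ contains that of $w$, with $v(h_i)\ge m$, $v(\varphi_j)=w(\varphi_j)$ and $a(v)\le A_\omega(w)$.
\item For every $C$ there is an $m$ with the following property. If $v$ is centered on $V$ with $a(v)\le C$, $v(\delta)\le C$ and $v(h_i)\ge m$ for all $i$, then there is a $w$ centered on $\overline W$ with $w(\varphi_j)=v(\varphi_j)$ and $A_\omega(w)\le a(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $V\to V/g$ is \'etale at the generic point of $W$, and we may choose $\psi$ to be a unit there. Apply Construction~\ref{constr:retr} to $\Omega,\delta,h_i,\varphi_j$, with $Y\to V/g$ an isomorphism at the generic point of $W/g$. Let $H_i\subseteq D$ be the component defined by $h_i$ and let $W'$ be the proper transform of $W/g$. Every component of $H_1\cap\ldots\cap H_e$ meets the locus $\delta\ne0$ and gives a log canonical center. Thus $W'=H_1\cap\ldots\cap H_e$. We have $a(\ord_{H_i})=0$. For the other components $E$ of $D$, adjunction shows that $A_\omega$ takes the value $a(\ord_E)$ on the components of $E\cap W'$.

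For (1), take the retraction of $w$ on $W'$ and extend it to a monomial valuation on $Y$ by giving large integral weights to the $H_i$.

For (2), we have $\sum n_Ea(\ord_E)\le C$. The weights $n_E$ with $\ord_E\delta>0$ are bounded because $v(\delta)\le C$. All remaining $E$ other than the $H_i$ have $a(\ord_E)>0$, so their weights are bounded too. For large $m$, it follows that $n_{H_i}>0$ for all $i$. Hence $v^\flat$ is centered at a stratum of $W'$. The monomial valuation on $W'$ at this stratum with the weights $n_E$ extends to the desired $w$.
\end{proof}

\begin{remark}\label{rem:ioa}
If $W$ is canonical, then inversion of adjunction~\cite{Ka07,KM} shows that the pair is log canonical near $W$ with $W$ as a minimal log canonical center. So the second assumption of Lemma~\ref{lem:restrict} holds near every point of $W$. For $e\le1$, it holds on all of $V_\delta$.
\end{remark}

Let $\KK\supseteq\CC$ be algebraically closed and $O:=\KK[[t]]$. A \emph{cylinder} in $O^N$ is the preimage of a constructible subset of some $(O/t^k)^N$. Codimensions and components are taken at any sufficiently high level $k$, and the empty set has codimension $\infty$.

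\begin{construction}\label{constr:arcs}
Let $u$ be a valuation of type $g$ on $L$, where $g^q=1$. Extend $u$ monomially to $L(t^{1/q})$ by $u(t)=1$, and let $g$ multiply $t^{1/q}$ by $e^{2\pi i/q}$. Then $t$ is a uniformizer of the field of invariants. Completing that field and passing to an algebraically closed residue field $\KK$ gives an embedding $\gamma\colon L\to\KK((t^{1/q}))$ with $\gamma(\varphi)\in t^{u(\varphi)}O^*$ for all eigenfunctions $\varphi$.

For $x\in\QQ^N$, extend $g$ to $L(z_1,\ldots,z_N)$ by $g^*z_l=e^{2\pi ix_l}z_l$. Let $m\in\QQ^p$ and let $\varphi_1,\ldots,\varphi_p\in L[z]$ be eigenfunctions with eigenvalues $e^{2\pi im_j}$. Applying $\gamma$ to their coefficients, we obtain a cylinder
$$Z(x,m):=\{y\in O^N;\ \ord_t\varphi_j(t^{x_1}y_1,\ldots,t^{x_N}y_N)\ge m_j\text{ for all }j\}.$$
We denote its codimension by $\kappa(x,m)$.
\end{construction}

Let $\omega_L$ be a top form of $L$ and $\Omega:=\omega_L\wedge dz_1\wedge\ldots\wedge dz_N$. The correspondence between cylinders and divisorial valuations given by the change of variables formula~\cite{DL,ELM} reads
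\begin{equation}\label{eq:arcs}
A_{\omega_L}(u)+\sum x_l+\kappa(x,m)\ =\ \min A_\Omega(v).
\end{equation}
Here $v$ runs through the valuations of type $g$ on $L(z)$ that extend $u$ and satisfy $v(z)\ge x$ and $v(\varphi)\ge m$. Indeed, after adjoining $t^{1/q}$, such a $v$ defines a multiplicity one divisor on a model over $O$ of the affine space with coordinates $y_l=t^{-x_l}z_l$. The sections through its general points form a cylinder whose codimension is the order of $dy_1\wedge\ldots\wedge dy_N$. Conversely, each component of $Z(x,m)$ arises from a multiplicity one divisor, and restricting that divisor to $L(z)$ does not increase the log discrepancy.

\begin{remark}\label{rem:arcs}
We also use two variants of~\eqref{eq:arcs}.
\begin{enumerate}
\item If $L=\CC$ and all $x_l>0$, then the $z_l$ may be local coordinates at a fixed point $o$ of a smooth variety, with $\varphi_j$ regular at $o$ and $v$ centered at $o$.
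\item If $u$ is trivial, then the inequality $\le$ holds with any $\CC$-embedding $L\to\KK[[t]]$ in place of $\gamma$. In this case the above divisor lies on a smooth scheme over $L[t]$, which we pull back along $L[t]\to\KK[[t]]$.
\end{enumerate}
\end{remark}

\section{Bounding contact orders}

Here we show that small log discrepancies on a smooth variety are already attained at bounded contact orders. Let $O=\CC[[t]]$. For $f\in O[y_1,\ldots,y_N]^p$ and $m\in\ZZ_{\ge0}^p$, set
$$Z_m(f):=\{y\in O^N;\ \ord_tf_j(y)\ge m_j\text{ for all }j\},$$
and let $\kappa_m(f)$ be the codimension of this cylinder. It depends only on $f$ modulo $t^{|m|}$.

\begin{proposition}\label{prop:bound}
For $N\ge0$ and $b\in\RR_{>0}^p$ there is an integer $M$ with the following property. Let $f\in O[y_1,\ldots,y_N]^p$, let $C\ge1$ be an integer and let $d\ge-C$ be real. If the inequality
$$\kappa_m(f)-\bangle{b,m}\le d$$
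has a solution $m$, then it has one with $|m|\le MC$.
\end{proposition}

The linear dependence on $C$ is what allows an induction on $N$. We begin with polynomials of bounded degree.

\begin{lemma}\label{lem:poly}
Fix $N$, $b$ and an integer $D\ge1$. Given $f,C,d$ as above, call $(m,\rho)\in\ZZ_{\ge0}^{p+1}$ \emph{good for $f$} if
$$|m|\le D\rho,\qquad \operatorname{codim}\bigl(Z_m(f)\cap t^\rho O^N\bigr)-\bangle{b,m}\le d,$$
where the codimension is taken in $O^N$. There is an $M=M(N,b,D)$ such that every $f$ of degree less than $D$ which has a good pair has one with $|m|\le MC$.
\end{lemma}

\begin{proof}
The tuples $f$ in question are the arcs of a fixed affine space of coefficients. We prove the assertion for the arcs of a closed subset $P$ of this space, by Noetherian induction on $P$. We may assume $P$ irreducible. Let $F_1,\ldots,F_p$ be the universal polynomials on $P\times\CC^N$.

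By weak toroidalization~\cite[Thm.~1.1]{ADK}, there are projective birational morphisms $Y\to P\times\CC^N$ and $P'\to P$ from smooth varieties with simple normal crossing boundaries such that the induced map $Y\to P'$ is a toroidal morphism. Moreover, the complement $U$ of the boundary of $Y$ embeds openly into $P\times\CC^N$, and we can arrange that the $y_l$ and the non-zero $F_j$ are units on $U$. Choose a proper closed subset $P_1\subseteq P$ containing the image of the boundary of $P'$, such that over $P\setminus P_1$ the map $P'\to P$ is an isomorphism and $U$ meets all fibers. Let $M_1$ be the constant for $P_1$.

An arc $(f,y)$ with generic point in $U$ lifts to $Y$. Let $x=(x_E)$ be its contact orders with the boundary components. The orders of the $y_l$ and of the non-zero $F_j$ are linear forms $y_l(x)$ and $F_j(x)$. So is the order $\Lambda(x)$ of $dy_1\wedge\ldots\wedge dy_N$, regarded as a section of the relative logarithmic canonical sheaf of $Y\to P'$. Since this morphism is log smooth, change of variables gives the following.
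\begin{itemize}
\item[$(\dagger)$] The $y'\in O^N$ for which $(f,y')$ has the same contact orders $x$ form a cylinder of pure codimension $\Lambda(x)$.
\end{itemize}

Let $(m,\rho)$ be good for $f$. We may assume that $f$ is not an arc of $P_1$. Take $y$ general in a component of $Z_m(f)\cap t^\rho O^N$ of least codimension. Let $E_1,\ldots,E_r$ be the boundary components met by the lift of $(f,y)$. Its contact orders satisfy
\begin{equation}\label{eq:system}
x_1,\ldots,x_r\ge1,\qquad 0\le m_j\le F_j(x),\qquad 0\le\rho\le y_l(x),\qquad |m|\le D\rho,
\end{equation}
where the upper bound on $m_j$ is omitted if $F_j=0$. By $(\dagger)$, they also satisfy $\Lambda(x)-\bangle{b,m}\le d$. Choose formal toric coordinates at the closed point of the lift, with $E_i$ given by $\xi_i=0$. Call $E_i$ \emph{vertical} if it maps into the boundary of $P'$. The map to $P'$ does not involve the $\xi_i$ of the other components.

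\smallskip\noindent\emph{Case 1: some vertical $E_i$ has $x_i\ge M_1C$.}
Multiply the coordinate $\xi_i$ of the arc by $\lambda\in\CC$. This gives arcs $(f_\lambda,y_\lambda)$ whose coefficients are polynomials in $\lambda$, and $f_\lambda\equiv f$ modulo $t^{M_1C}$. For $\lambda\ne0$, by $(\dagger)$, the set $Z_m(f_\lambda)\cap t^\rho O^N$ has codimension at most $\Lambda(x)$ at $y_\lambda$. By semicontinuity of the fiber dimension, the same holds for $\lambda=0$. So $(m,\rho)$ is good for $f_0$, which is an arc of $P_1$. Hence $f_0$ has a good pair $(m',\rho')$ with $|m'|\le M_1C$, and this pair is good for $f$.

\smallskip\noindent\emph{Case 2: all vertical $E_i$ have $x_i<M_1C$.}
Multiplying the other $\xi_i$ by powers of $t$ does not change $f$. So by $(\dagger)$, any integral solution of~\eqref{eq:system} with the same vertical coordinates and with $\Phi:=\Lambda(x)-\bangle{b,m}\le d$ gives a good pair for $f$.

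By Gordan's lemma, the integral solutions of~\eqref{eq:system} are the vectors $s_0+\sum n_ks_k$ with $n_k\in\ZZ_{\ge0}$, where $s_0$ runs through a finite set and $s_1,s_2,\ldots$ are finitely many fixed non-negative integral vectors. Write our solution in this way. If $s_k$ has a non-zero vertical coordinate, then $n_k<M_1C$. Among the other $s_k$, discard those with $\Phi(s_k)\ge0$. For the rest, replace $n_k$ by $\min(n_k,M_2C)$, where $M_2$ is so large that a single such coefficient equal to $M_2C$ forces $\Phi\le-C$. The new solution has the same vertical coordinates, satisfies $\Phi\le d$, and is bounded by a constant times $C$. As only finitely many systems~\eqref{eq:system} occur, the constants depend only on $P$, $b$ and $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
Choose a solution with $|m|$ minimal. If $N=0$, then $\kappa_{m'}(f)=0$ for all $m'\le m$, and minimality gives $\bangle{b,m}\le C+|b|$.

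Let $N\ge1$ and let $M'$ be the constant for $N-1$. Take a component $Z\subseteq Z_m(f)$ of least codimension. Let $\rho\ge0$ be maximal such that $Z$ is constant modulo $t^\rho$. After a translation and renumbering, we have $Z\subseteq t^\rho O^N$, and the coefficient of $t^\rho$ in $y_1$ is not constant on $Z$.

The projection $y_1\colon Z\to t^\rho O$ is dominant. Indeed, $Z$ is the closure of the set of sections of a smooth birational model over $O$ with irreducible special fiber; see~\cite{ELM}. The function $t^{-\rho}y_1$ is regular on this model and non-constant on the special fiber. Thus it is smooth at a general point of that fiber, and Hensel's lemma applies.

For general $\eta\in t^\rho O$, the tuple $f_\eta:=f(\eta,y_2,\ldots,y_N)$ therefore satisfies
$$\kappa_m(f_\eta)-\bangle{b,m}\le d-\rho.$$
By induction, this inequality has a solution $m'$ with $|m'|\le M'(C+\rho)$. One of these finitely many $m'$ works for a dense set of $\eta$. Since $t^\rho O$ has codimension $\rho$, we obtain $\kappa_{m'}(f)-\bangle{b,m'}\le d$. So minimality gives $|m|\le M'(C+\rho)$.

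If $\rho\le C$, we are done. Otherwise $|m|\le D\rho$ with $D:=2M'$. Let $\bar f$ consist of the terms of $f$ of degree less than $D$. Whenever $|m'|\le D\rho'$, the sets $Z_{m'}(f)$ and $Z_{m'}(\bar f)$ agree inside $t^{\rho'}O^N$. Hence $(m,\rho)$ is good for $\bar f$, and the good pair provided by Lemma~\ref{lem:poly} gives the required solution for $f$.
\end{proof}

\section{Linear models}

We introduce linear models, state the main result about them and treat local complete intersections. Throughout, $b\in\RR_{>0}^p$ is fixed.

A \emph{framed variety} is an affine variety $X$ with Gorenstein canonical singularities, together with a generator $\omega$ of its canonical sheaf and non-zero functions $f_1,\ldots,f_p\in\OOO(X)$, such that
$$A_b(v):=A_\omega(v)-\sum b_jv(f_j)\ \ge\ 0$$
holds for all valuations centered on $X$. Automorphisms of a framed variety are required to multiply $\omega$ and each $f_j$ by constants.

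\begin{definition}\label{def:model}
Let $g$ be an automorphism of finite order of a framed variety $X$, and let $v$ be a valuation of type $g$ with center $Z\subseteq X$. A \emph{linear model of size $C$} for $v$ consists of a point $\zeta\in\QQ_{\ge0}^N$ and affine linear forms $\ell_0,\ldots,\ell_p$ on $\QQ^N$ with integral coefficients, such that the following holds.
\begin{enumerate}
\item The numbers $N$, $|\zeta|$ and the absolute values of all coefficients are at most $C$.
\item We have $\ell_0(\zeta)-\sum b_j\ell_j(\zeta)\le A_b(v)$.
\item Let $k\ge1$ be an integer and let $\zeta'\in k\zeta+\ZZ^N$ satisfy $|\zeta'-\zeta|\le1/C$ and $\zeta'\ge(1-1/C)\zeta$. Then there is a valuation $w$ of type $g^k$ with center contained in $Z$ such that
$$A_\omega(w)\le\ell_0(\zeta'),\qquad w(f_j)\ge\ell_j(\zeta')\quad\text{for }j=1,\ldots,p.$$
\end{enumerate}
\end{definition}

A model of size $C$ is also one of every larger size.

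\begin{example}
Let $X=\CC^n$ with $\omega=dz_1\wedge\ldots\wedge dz_n$ and $f_j=z_j$, where $b_j\le1$. The monomial valuation with weights $\zeta\in[0,1]^n$ has the linear model $\ell_0=\sum\zeta_l$, $\ell_j=\zeta_j$. In~(3), one takes the monomial valuation with weights $\zeta'$.
\end{example}

The complexity of an action of a quasitorus $H$ is that of its unit component $\TT$.

\begin{theorem}\label{thm:model}
There is a constant $C=C(n,b)$ with the following property. Let $X$ be a terminal framed variety of dimension $n$ with an effective action of complexity two of a quasitorus $H$. Then every $\TT$-invariant valuation centered on $X$ whose type lies in $H$ has a linear model of size $C$.
\end{theorem}

The proof is completed in Section~\ref{sec:add}. Its first step needs no torus action.

\begin{proposition}\label{prop:lci}
Let the framed variety $X$ of dimension $n$ be a local complete intersection, and let $g$ be an automorphism of finite order. Then every valuation $v$ of type $g$ centered on $X$ has a linear model of a size depending only on $n$ and $b$. Moreover, the valuations $w$ of Definition~\ref{def:model}~(3) can be chosen with the same center as $v$.
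\end{proposition}

\begin{lemma}\label{lem:move}
In the situation of Remark~\ref{rem:arcs}~(1), let $m\ge0$ and let $0<\varepsilon<1$ satisfy $\varepsilon(m_j+1)<1$ for all $j$. Assume that
$$(x',m')\in k(x,m)+\ZZ^{N+p},\qquad x'\ge(1-\varepsilon)x,\qquad m'_j\le m_j+\varepsilon\ \text{ for all } j.$$
Then $\kappa(x',m')\le\kappa(x,m)$.
\end{lemma}

\begin{proof}
Expand $\varphi_j=\sum c_\mu z^\mu$. For $c_\mu\ne0$, the numbers $e_\mu:=\bangle{\mu,x}-m_j$ and $e'_\mu:=\bangle{\mu,x'}-m'_j$ are integers, and
$$e'_\mu\ \ge\ (1-\varepsilon)e_\mu-\varepsilon(m_j+1)\ >\ (1-\varepsilon)e_\mu-1.$$
Thus $e'_\mu\ge\min(e_\mu,0)$. For $\lambda\in\CC$, let $Z_\lambda\subseteq O^N$ be given by the conditions
$$\sum_{e_\mu<0}c_\mu\,t^{e_\mu}(t+\lambda)^{e'_\mu-e_\mu}\,y^\mu\ \in\ O,$$
one for each $j$. The sums are finite, so this is an algebraic family of closed cylinders, and $Z_0=Z(x',m')$. For $\lambda\ne0$, the unit $t+\lambda$ has roots in $O$, and the linear automorphism $y_l\mapsto(t+\lambda)^{x'_l-x_l}y_l$ maps $Z_\lambda$ onto $Z(x,m)$.

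The set $Z(x,m)$ is a cone when the coefficient of $t^i$ in $y_l$ is given the positive weight $x_l+i$. Hence for $\lambda\ne0$ every component of $Z_\lambda$ contains $y=0$. Semicontinuity of the fiber dimension along the zero section gives the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lci}]
Let $Z$ be the center of $v$. Choose $o\in Z$ such that Lemma~\ref{lem:point} applies to all powers of $g$. Near $o$, embed $X$ equivariantly into a smooth affine variety $V$ whose dimension $N$ is the embedding dimension of $X$ at $o$. Choose eigenfunctions $z_1,\ldots,z_N$ generating the ideal of $o$ and eigenfunctions $h_1,\ldots,h_e$ generating that of $X$, where $e=N-n$. Extend the $f_j$ to eigenfunctions on $V$.

A power of $g$ acting trivially on $X$ acts trivially on the tangent space at $o$, hence on $V$. So by Remark~\ref{rem:ioa}, after shrinking $V$, Lemma~\ref{lem:restrict} applies to all powers of $g$, with $\delta=1$ and $\Omega=dz_1\wedge\ldots\wedge dz_N$. The residue agrees with $\omega$ up to a unit. As the $h_i$ vanish to order two at $o$, log canonicity gives $2e\le N$, that is, $N\le2n$.

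Set $\varphi:=(h,f)$ and $b':=(1,\ldots,1,b)$. Let $x\in(0,1]^N$ be given by the eigenvalues of the $z_l$. Call $m=(m_h,m_f)\ge0$ \emph{admissible} if $\varphi_j$ has eigenvalue $e^{2\pi im_j}$ for all $j$, and put
$$\Psi(m):=|x|+\kappa(x,m)-\bangle{b',m}.$$
The pair $(V,\sum b'_j\ddiv\varphi_j)$ is log canonical near $o$ by inversion of adjunction. Thus~\eqref{eq:arcs} gives $\Psi(m)\ge0$ for all admissible $m$. By Lemma~\ref{lem:point}, Lemma~\ref{lem:restrict}~(1) and~\eqref{eq:arcs}, some admissible $m$ satisfies
\begin{equation}\label{eq:psi}
\Psi(m)\le A_b(v)+\dim Z.
\end{equation}

The fractional parts $\{m_j\}$ are the same for all admissible $m$, and the series $t^{-\{m_j\}}\varphi_j(t^{x_1}y_1,\ldots,t^{x_N}y_N)$ lie in $\CC[y][[t]]$. After truncation at a sufficiently high power of $t$, Proposition~\ref{prop:bound} applies to them, with $d=\kappa(x,m)-\bangle{b',\lfloor m\rfloor}\ge-N$. So we may assume that $|m|$ in~\eqref{eq:psi} is bounded in terms of $n$ and $b$. Then $\kappa:=\kappa(x,m)\le|m|$ is bounded as well, since $Z(x,m)$ is non-empty and defined by at most $|m|$ equations. Set
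$$\zeta:=(x,m),\qquad \ell_0(x',m'):=\sum x'_l+\kappa-\sum m'_{h_i}-\dim Z,\qquad \ell_j(x',m'):=m'_{f_j}.$$
Then Definition~\ref{def:model}~(2) is~\eqref{eq:psi}. Choose $C>|m|+1$ such that (1) holds.

Let $\zeta'=(x',m')$ be as in (3). Lemma~\ref{lem:move} gives $\kappa(x',m')\le\kappa$. Following~\cite{EMY}, we now raise the orders along the $h_i$. Increasing $m'_{h_i}$ by one adds one equation. It vanishes at $y=0$, which lies on every component of the cylinder, so the codimension grows by at most one. Hence~\eqref{eq:arcs} yields valuations $v'$ of type $g^k$ centered at $o\in V$, with all $v'(h_i)$ as large as we wish, such that
$$A_\Omega(v')-\sum v'(h_i)\le\ell_0(\zeta')+\dim Z,\qquad v'(f_j)\ge\ell_j(\zeta').$$
Apply Lemma~\ref{lem:restrict}~(2) to the functions $f_j$ and $z_l$. We obtain a valuation centered at $o\in X$, and Lemma~\ref{lem:point} turns it into the desired $w$ with center $Z$.
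\end{proof}

\begin{remark}\label{rem:descent}
Let $X'\to X$ be a dominant, generically finite morphism of framed varieties such that the frame of $X'$ is the pullback of that of $X$. Let $g'$ lift $g$, and let $v'$ be an extension of $v$ which is of type $g'$ and centered on $X'$. Restricting valuations shows that every linear model of $v'$ is one of $v$.
\end{remark}

\section{Actions with trivial tail cone}

Let a quasitorus $H$ act effectively on a framed variety $X=\Spec R$. Homogeneous always means $H$-homogeneous unless another group is named. The \emph{tail cone} $\sigma$ consists of the rational one-parameter subgroups $\xi$ of $\TT$ with $\bangle{\deg\varphi,\xi}\ge0$ for all non-zero homogeneous $\varphi\in R$. It is a pointed polyhedral cone. In this section we use Cox rings to treat the case $\sigma=0$.

\begin{proposition}\label{prop:hyp}
Assume that the action has complexity two and that $\sigma=0$. Then every valuation centered on $X$ whose type lies in $H$ has a linear model of a size depending only on $\dim X$ and $b$.
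\end{proposition}

For a finite family $\DDD$ of effective Weil divisors on a normal scheme $Y$, we write
$$S(Y,\DDD):=\bigoplus_{n\in\ZZ^\DDD}\Gamma\Bigl(Y,\OOO\bigl(\textstyle\sum n_DD\bigr)\Bigr)\,T^n,\qquad T^n:=\prod T_D^{n_D}.$$

\begin{lemma}\label{lem:surface}
Let $B$ be the henselization of a surface at a quotient singularity or a smooth point, and let $Y\to B$ be a projective resolution. If $\DDD$ generates $\Pic(Y)$, then $S(Y,\DDD)$ is of finite type over $B$ and a local complete intersection.
\end{lemma}

\begin{proof}
We use Lipman's results on rational singularities~\cite{Lip}. The exceptional curves $E$ form a simple normal crossing tree of projective lines, $\Pic(Y)$ is free with a basis $L_E$ dual to the $E$, and nef line bundles are globally generated. In particular, $S(Y,\DDD)$ is a Laurent polynomial ring over the Cox ring $\RRR(Y)$, and it suffices to treat the latter.

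The Cox ring of the minimal resolution of a quotient $\CC^2/\Gamma$ is a polynomial ring or a hypersurface ring~\cite{DB}. This gives the assertion for the minimal resolution of~$B$. It remains to pass from $Y$ to its blow-up $Y'$ at a closed point $o$. Let $J\subseteq\RRR(Y)$ be the ideal spanned by the sections vanishing at $o$. We claim that $J$ is generated by two sections $s_1,s_2$ which are local coordinates at $o$.

This is clear if $Y=B$. Otherwise, $o$ lies on an exceptional curve $E$, and we let $s_1$ be its canonical section. For nef $L$, the restriction $\Gamma(Y,L)\to\Gamma(E,L)$ is onto. For the basis elements this follows from global generation, since their degree on $E$ is zero or one, and the general case follows by taking products. Choose $s\in\Gamma(Y,L_E)$ vanishing at $o$ but not on $E$. If $o$ lies on a second exceptional curve $E'$, let $s_2$ be the canonical section of $E'$. It divides $s$, because $L_E\cdot E'=0$. Otherwise set $s_2:=s$.

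To see $J=\bangle{s_1,s_2}$, it suffices to consider a section $\varphi\in\Gamma(Y,L)$ vanishing at $o$ whose divisor has no exceptional component. Then $L$ is nef with $L\cdot E\ge1$, so $L-L_E$ is nef. Hence there is a $\varphi'\in\Gamma(Y,L-L_E)$ such that $\varphi-s\varphi'$ vanishes on $E$. This proves the claim.

By induction on $k$, the sections of multiplicity at least $k$ at $o$ span $J^k$. So $\RRR(Y')$ is the extended Rees algebra of $J$; compare~\cite{HKL}. Since $s_1,s_2$ have no common divisor, they form a regular sequence, and
$$\RRR(Y')=\RRR(Y)[U,U_1,U_2]/\bangle{s_1-UU_1,\ s_2-UU_2}.$$
This is again a local complete intersection.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
Let $v$ be of type $g\in H$ with center $Z$, and set $B:=\Spec R^H$. As $\sigma=0$, every non-zero homogeneous element of $R$ divides a non-zero invariant one. Thus $\CC(B)=\CC(X)^H$, and no invariant divisor dominates $B$. So $B$ is a surface. It is of klt type by~\cite{BGLM} and hence has quotient singularities. For every $H$-prime divisor $P$ on $X$, the order along $P$ restricts on $\CC(B)$ to $\mu_P\ord_{D(P)}$, with an integer $\mu_P\ge1$ and a prime divisor $D(P)$ over $B$. All curves on $B$ occur among the $D(P)$, and only finitely many $D(P)$ are exceptional.

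Fix a closed point $\beta$ in the image of $Z$. By Remark~\ref{rem:descent}, we may replace $B$ by an affine \'etale neighborhood of $\beta$, the variety $X$ by a component of the base change, and $H$ by its stabilizer. Choose homogeneous rational functions $\varphi_i$ whose degrees generate the character group of $H$, and a resolution $Y\to B$ on which all $D(P)$ appear. Let $\DDD$ be a finite set of curves on $Y$ containing the exceptional curves and all $D(P)$ with $P$ in the divisor of some $\varphi_i$. After a further base change, we may assume that $\DDD$ generates the Picard group of $Y$ over the henselization at $\beta$. Let $\PPP$ be the finite set of all $P$ with $D(P)\in\DDD$. The algebra $S:=S(X,\PPP)$ is finitely generated by~\cite{BCHM}, as $X$ is klt.

The group $H$ acts on $S$, and the elements $\varphi_iT^{-\ddiv\varphi_i}$ are homogeneous units. Therefore $\Spec S\to\Spec S^H$ is an $H$-torsor. The part of degree $n$ of $S^H$ consists of the $\varphi\in\CC(B)$ which are regular off $\DDD$ and satisfy $\mu_P\ord_{D(P)}\varphi\ge-n_P$ for all $P\in\PPP$. As in~\cite{HS}, this gives
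$$S^H=S(Y,\DDD)[T_P;\ P\in\PPP]\Big/\Bigl\langle T_D-\prod_{D(P)=D}T_P^{\mu_P};\ D\in\DDD\Bigr\rangle.$$
Indeed, the part of degree $n$ on the right consists of the functions with pole order at most $\min_{D(P)=D}\lfloor n_P/\mu_P\rfloor$ along each $D\in\DDD$, where an empty minimum imposes no condition.

A relation with empty product reads $T_D=1$. Imposing it amounts to inverting $T_D$ and splitting off a Laurent variable. Each of the other relations is a non-zero divisor in a polynomial ring in new variables. So Lemma~\ref{lem:surface} shows that $\Spec S$ is a local complete intersection along the fiber over $\beta$. Let $\TT':=(\CC^*)^\PPP$ be the grading torus. The locus where $\Spec S$ is not a local complete intersection is closed and $(\TT'\times H)$-invariant, so its image in $B$ is closed. After shrinking $B$, it is empty.

The good quotient $\Spec S\to X$ by $\TT'$ is a torsor over the smooth locus of $X$, and the complement of this torsor has codimension at least two; see~\cite[Ch.~1]{ADHL}. For a general character of $\TT'$, all semistable points have finite stabilizers, and their quotient is projective and birational over $X$. Hence $v$ has a center on a chart $\Spec S[(u_1\cdots u_r)^{-1}]^{\TT'}$, where the $u_i$ are $(\TT'\times H)$-homogeneous and their $\TT'$-degrees form a basis of $\QQ^\PPP$. Let $W\subseteq\Spec S$ be given by $u_1=\ldots=u_r=1$.

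The map $\TT'\times W\to\Spec S$ is \'etale. So $W$ is a normal local complete intersection, and $W\to X$ is \'etale in codimension one. Its components are thus framed by pullback. The subgroup of $\TT'\times\bangle g$ fixing all $u_i$ is finite and surjects onto $\bangle g$, and the quotient of $W$ by it has function field $\CC(X)^g$. Consequently, $v$ extends to a valuation centered on a component of $W$ whose type lifts $g$. Proposition~\ref{prop:lci} and Remark~\ref{rem:descent} finish the proof.
\end{proof}

\section{Adding valuations}\label{sec:add}

In this section we prove Theorem~\ref{thm:model}. Let $X=\Spec R$ and $H$ be as in that theorem. For a rational one-parameter subgroup $\xi$, let $\exp(\xi)\in\TT$ be the element acting on homogeneous functions $\varphi$ by $e^{2\pi i\bangle{\deg\varphi,\xi}}$. There is a $\TT$-invariant valuation $v_\xi$ with $v_\xi(\varphi)=\bangle{\deg\varphi,\xi}$. It is of type $\exp(\xi)$ and has $A_\omega(v_\xi)=\bangle{\deg\omega,\xi}$.

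The following statement lets us add two valuations, neither of which needs to come from a one-parameter subgroup.

\begin{proposition}\label{prop:add}
Let $\xi\ne0$ lie on an extremal ray of $\sigma$, and let $F\subseteq X$ be the center of $v_\xi$. Let $w_1$ be a valuation of type $g\in H$ centered on $X$, and let $w_2$ be a valuation of type $\exp(\xi)$ with center $F$. Given finitely many non-zero homogeneous $\varphi_j\in R$, there is a valuation $w$ of type $g\exp(\xi)$, centered on $X$, with
$$A_\omega(w)\le A_\omega(w_1)+A_\omega(w_2),\qquad w(\varphi_j)\ge w_1(\varphi_j)+w_2(\varphi_j).$$
\end{proposition}

\begin{construction}\label{constr:ambient}
Let $\xi$ and $F$ be as in Proposition~\ref{prop:add}. Then $\xi$ grades $R$ non-negatively, and the part of degree zero is $\OOO(F)$. The weights of $\OOO(F)$ span a facet of the weight cone of $R$. Hence $\dim F\ge\dim\TT-1=\dim X-3$. Terminal Gorenstein singularities are smooth or hypersurface singularities in codimension at most three, by Reid's theorem~\cite[Cor.~5.38]{KM} applied to general hyperplane sections. So $X$ has this property at the generic point of $F$.

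Set $L:=\CC(F)$. Choose homogeneous $z_1,\ldots,z_N\in R$ of positive $\xi$-degree that minimally generate the graded $L$-algebra $R\otimes_{\OOO(F)}L$. Their ideal of relations is zero or generated by one homogeneous $h\in L[z]$. In the first case, omit $h$ from what follows. Put $V:=F\times\CC^N$. For a suitable non-zero homogeneous $\delta\in\OOO(F)$, the variety $F_\delta$ is smooth, its canonical sheaf has a homogeneous generator $\omega_L$, and $X_\delta$ is the hypersurface $h=0$ in $V_\delta$. All units of $X_\delta$ come from $F_\delta$. So we may assume that $\omega$ is the residue of $\Omega/h$, where $\Omega:=\omega_L\wedge dz_1\wedge\ldots\wedge dz_N$. By Remark~\ref{rem:ioa}, Lemma~\ref{lem:restrict} applies to $X_\delta\subseteq V_\delta$ and every element of $H$ of finite order.
\end{construction}

\begin{proof}[Proof of Proposition~\ref{prop:add}]
We may assume that the $\varphi_j$ generate $R$; then the asserted inequalities imply that $w$ is centered on $X$. Lift the $\varphi_j$ to homogeneous elements of $L[z]$ and set $\varphi_0:=h$. Let $m_*$ be the constant of Lemma~\ref{lem:restrict}~(2) for the automorphism $g\exp(\xi)$ and
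$$C:=\max\bigl(A_\omega(w_1)+A_\omega(w_2),\,w_1(\delta)\bigr).$$
By Lemma~\ref{lem:restrict}~(1), there are valuations $v_1,v_2$ centered on $V$, of the same types as $w_1,w_2$, such that $v_i(h)\ge m_*$, $a(v_i)\le A_\omega(w_i)$, and $v_i$ agrees with $w_i$ on $\delta$ and on the $\varphi_j$ with $j\ge1$. The center of $v_2$ contains $F\times\{0\}$, so $v_2$ is trivial on $L$. Let $u$ be the restriction of $v_1$ to $L$, and let $\gamma$ be as in Construction~\ref{constr:arcs}. Write
$$x:=v_1(z),\qquad m:=v_1(\varphi),\qquad x':=v_2(z),\qquad m':=v_2(\varphi).$$
We claim that the cylinders defined by $\gamma$ satisfy
\begin{equation}\label{eq:collide}
\kappa(x+x',m+m')\ \le\ \kappa(x,m)+A_\Omega(v_2)-|x'|.
\end{equation}

For $\varphi_j=\sum c_\mu z^\mu$ and a new variable $\lambda$, consider
$$\Phi_j(y):=\sum\gamma(c_\mu)\,t^{\bangle{\mu,x}-m_j}\,(t+\lambda)^{\bangle{\mu,x'}-m'_j}\,y^\mu.$$
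Since $v_1$ is of type $g$, we have $\gamma(c_\mu)t^{\bangle{\mu,x}-m_j}\in\KK((t))$. Since $v_2$ is of type $\exp(\xi)$, which acts trivially on $L$, the exponents of $t+\lambda$ are integers. Choose $r\ge1$ such that $\pi:=t^r(t+\lambda)^r$ clears all denominators. The ring $Q:=\KK[[t,\lambda]]/\bangle\pi$ is free of rank $2r$ over $\KK[[\lambda]]$. The equations $\pi\Phi_j(y)=0$ for $y\in Q^N$ thus define a closed subscheme $\mathcal Z$ of the affine space of dimension $2rN$ over $\KK[[\lambda]]$.

The special fiber of $\mathcal Z$ is a truncation of $Z(x+x',m+m')$. Over an algebraic closure $\KK'$ of $\KK((\lambda))$, the ring $Q$ splits into a factor at $t=0$ and a factor at $t=-\lambda$. So the geometric generic fiber of $\mathcal Z$ is a product. At $t=0$, the powers of the unit $t+\lambda$ are absorbed by rescaling the $y_l$ and the equations. The first factor therefore has codimension $\kappa(x,m)$. At $t=-\lambda$, put $s:=t+\lambda$. Now $t$ is a unit of $\KK'[[s]]$, and after choosing a root of it, $\gamma$ becomes an embedding $L\to\KK'[[s]]$. Absorbing the powers of $t$, we find that the second factor is a truncation of $Z(x',m')$ for this embedding. By Remark~\ref{rem:arcs}~(2), its codimension is at most $A_\Omega(v_2)-|x'|$.

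Give all coordinates of $y_l$ the $\xi$-degree of $z_l$. These weights are positive and the $\Phi_j$ are homogeneous, so $\mathcal Z$ is a family of cones. Each component of the generic fiber meets the zero section, and hence the dimension of the special fiber is at least that of the generic one. This proves~\eqref{eq:collide}.

By~\eqref{eq:arcs}, we have $A_{\omega_L}(u)+|x|+\kappa(x,m)\le A_\Omega(v_1)$. Using~\eqref{eq:collide} and~\eqref{eq:arcs} once more, we obtain a valuation $v$ of type $g\exp(\xi)$ extending $u$ with
$$v(z)\ge x+x',\qquad v(\varphi)\ge m+m',\qquad A_\Omega(v)\le A_\Omega(v_1)+A_\Omega(v_2).$$
It is centered on $V$ and satisfies $v(\delta)=w_1(\delta)$, $v(h)\ge m_*$ and $a(v)\le a(v_1)+a(v_2)$. Lemma~\ref{lem:restrict}~(2) gives the desired $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Let $v$ be $\TT$-invariant of type $g$ with center $Z$. For $\xi\in\sigma$, let $v-\xi$ be the $\TT$-invariant valuation taking the value $v(\varphi)-\bangle{\deg\varphi,\xi}$ on $\TT$-homogeneous functions. It is of type $g\exp(-\xi)$, and $A_b(v-\xi)=A_b(v)-A_b(v_\xi)$.

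Fix homogeneous generators $\varphi_j$ of $R$ that include the $f_j$ and generators of the ideal of $Z$. The $\xi\in\sigma$ with $(v-\xi)(\varphi_j)\ge0$ for all $j$ form a rational polytope. Choose $\xi$ in it maximal for the partial order given by $\sigma$, and set $v_0:=v-\xi$. Let $X_0\subseteq X$ be obtained by inverting the $\varphi_j$ with $v_0(\varphi_j)=0$. Then $v_0$ is centered on~$X_0$. The tail cone of $X_0$ is trivial, since a small multiple of any of its elements could be added to $\xi$. So Proposition~\ref{prop:hyp} gives a linear model for $v_0$.

Write $\xi=\xi_1+\ldots+\xi_r$ with $r\le n$ and non-zero $\xi_i$ on extremal rays of $\sigma$. Then
$$A_b(v)=A_b(v_0)+A_b(v_{\xi_1})+\ldots+A_b(v_{\xi_r}).$$
By Construction~\ref{constr:ambient}, the variety $X$ is a local complete intersection near the generic point of the center $F_i$ of $v_{\xi_i}$. So Proposition~\ref{prop:lci} gives a linear model for $v_{\xi_i}$. Let $\zeta$ be the concatenation of the points of these $r+1$ models, and let each $\ell_j$ be the sum of the corresponding forms. Conditions (1) and (2) of Definition~\ref{def:model} hold for a $C$ that depends only on $n$ and $b$ and exceeds the sizes of all these models.

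Let $k$ and $\zeta'$ be as in (3). The $r+1$ models yield a valuation $w_0$ of type $g^k\exp(-k\xi)$ with center inside that of $v_0$, and valuations $w_i$ of type $\exp(k\xi_i)$ with center $F_i$. Applying Proposition~\ref{prop:add} $r$ times gives a valuation $w$ of type $g^k$ with
$$A_\omega(w)\le\sum_{i=0}^rA_\omega(w_i)\le\ell_0(\zeta'),\qquad w(\varphi_j)\ge\sum_{i=0}^rw_i(\varphi_j).$$
In particular $w(f_j)\ge\ell_j(\zeta')$. If $v(\varphi_j)>0$, then one of $v_0,v_{\xi_1},\ldots,v_{\xi_r}$ is positive on $\varphi_j$. Then so is the corresponding $w_i$, and hence $w$. Thus the center of $w$ is contained in $Z$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

It remains to pass from arbitrary pairs to framed varieties and to approximate. The approximation step is the one familiar from the toric case~\cite{Bo,Am06}.

\begin{construction}\label{constr:cover}
Let $U$ be a $\QQ$-factorial klt variety with an effective action of a torus $\TT$ of complexity two. Let $D_1,\ldots,D_p$ be invariant prime divisors such that $(U,\sum b_jD_j)$ is log canonical, and let $v$ be an integral $\TT$-invariant valuation centered on $U$. Choose a homogeneous rational top form $\omega_0$ and set $D_0:=\ddiv\omega_0$. After passing to an invariant affine open subset meeting the center of $v$, we have $qD_j=\ddiv\psi_j$ with an integer $q\ge1$ and homogeneous functions $\psi_j$.

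Let $\widetilde U$ be the normalization of $U$ in the field generated by roots $f_j:=\psi_j^{1/q}$, and set $\omega:=\omega_0/f_0$. The cover $\widetilde U\to U$ is \'etale in codimension one with an abelian Galois group $G$, and $\widetilde U$ is Gorenstein canonical. The lifts of the elements of $\TT$ form a quasitorus with kernel $G$ over $\TT$. Take an equivariant crepant terminalization $\widehat U\to\widetilde U$; see~\cite{BCHM,Pr}. An extension of $v$ to $\CC(\widehat U)$ has a type $g\in G$ and is invariant under the unit component of this quasitorus. Let $H$ be generated by the unit component and $g$. Any $H$-invariant affine open subset $X\subseteq\widehat U$ meeting the center of $v$, with the frame $\omega,f_1,\ldots,f_p$, satisfies the assumptions of Theorem~\ref{thm:model}.

Every valuation $w$ of type $g^k$ centered on $X$ restricts to an integral valuation on $U$. For each $\beta\in\RR^p$, its log discrepancy with respect to $(U,\sum\beta_jD_j)$ is $A_\omega(w)-\sum\beta_jw(f_j)$.
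\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider any sequence $a_i=\mld_{\eta_i}(X_i,\Delta_i)$ in $\mathcal M$. We show that it has a subsequence converging to a number $a$ with $a_i\ge a$, and that for finite $I$ this number is of the form stated in~(2). We pass to subsequences freely.

\smallskip\noindent\emph{Step 1: reductions.}
Multiplying by an affine space with trivial action, we may assume that the action is effective of complexity exactly two. Replacing $\eta_i$ by the generic point of $\overline{\TT\cdot\eta_i}$ changes $a_i$ by a bounded integer~\cite[Prop.~2.1]{Am99}. So we may assume that $\overline{\eta_i}$ is invariant and different from $X_i$. Take an equivariant log resolution on which the preimage of $\overline{\eta_i}$ is a divisor, and remove from $X_i$ the images of those of its components which do not dominate $\overline{\eta_i}$. Then $a_i$ is the least log discrepancy of an integral valuation with center contained in $\overline{\eta_i}$, and it is attained by an invariant divisor $E_i$.

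Pass to an equivariant $\QQ$-factorial dlt modification, and let $Z_i$ be the center of $E_i$ on it. On an invariant neighborhood $U_i$ of the generic point of $Z_i$, the boundary is $\sum_{j=1}^pb_{ij}D_{ij}$ with $Z_i\subseteq D_{ij}$ and $0\ne b_{ij}\in I\cup\{1\}$. We have $\sum_jb_{ij}\le\dim U_i$ by~\cite[Thm.~18.22]{Ko}. So we may assume that $p$ is constant and that the vectors $b_i=(b_{ij})_j$ increase weakly to some $b\in\RR^p_{>0}$. Raising the coefficients one at a time and using the ascending chain condition for log canonical thresholds~\cite{HMX}, we may assume that $(U_i,\sum b_jD_{ij})$ is log canonical.

Let $\alpha_i$ be the least log discrepancy, for this pair, of an integral valuation with center contained in $Z_i$. Then $\alpha_i\le a_i$, and $\alpha_i$ is attained by an invariant valuation $v_i$.

\smallskip\noindent\emph{Step 2: linear models.}
By Construction~\ref{constr:cover} and Theorem~\ref{thm:model}, the $v_i$ have linear models of a common size $C$. We may assume that the forms $\ell_0,\ldots,\ell_p$ do not depend on $i$ and that the points $\zeta_i$ converge to some $\zeta\in\RR^N_{\ge0}$. Set $\ell:=\ell_0-\sum b_j\ell_j$. For every $\zeta'$ satisfying the conditions of Definition~\ref{def:model}~(3) with respect to $\zeta_i$, we get
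\begin{equation}\label{eq:min}
\ell(\zeta_i)\ \le\ \alpha_i\ \le\ \ell(\zeta').
\end{equation}
The valuation obtained for $\zeta'=\zeta_i$ also shows $a_i\le\ell_0(\zeta_i)-\sum_jb_{ij}\ell_j(\zeta_i)$. Together with $\ell(\zeta_i)\le\alpha_i\le a_i$, this shows that the $a_i$ converge to $a:=\ell(\zeta)$.

\smallskip\noindent\emph{Step 3: approximation.}
The closure of the positive multiples of $\zeta$ in $\RR^N/\ZZ^N$ is a closed subgroup. Near zero it agrees with a linear subspace $\Lambda\subseteq\RR^N$. Consider a sufficiently short vector $\varepsilon\in k\zeta+\ZZ^N$, where $k\ge1$. Such vectors exist, lie in $\Lambda$, and are dense in a neighborhood of zero in $\Lambda$. Set
$$\zeta_i':=\zeta_i+\varepsilon+k(\zeta_i-\zeta)\ \in\ (k+1)\zeta_i+\ZZ^N.$$
For large $i$ we have $|\zeta'_i-\zeta_i|\le1/C$. We also have $\zeta_i'\ge(1-1/C)\zeta_i$. In the coordinates where $\zeta$ is positive, this holds because $\varepsilon$ is short. In those where $\zeta$ vanishes, $\varepsilon$ vanishes too, and the entry of $\zeta'_i$ is $k+1$ times that of $\zeta_i$.

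Let $\bar\ell$ be the linear part of $\ell$. For large $i$, inequality~\eqref{eq:min} gives
$$\bar\ell(\varepsilon)+k\,\bar\ell(\zeta_i-\zeta)\ \ge\ 0.$$
In the limit, $\bar\ell(\varepsilon)\ge0$. By density, $\bar\ell$ vanishes on $\Lambda$. The same inequality now yields
$$a_i\ \ge\ \ell(\zeta_i)\ \ge\ \ell(\zeta)\ =\ a$$
for large $i$, which proves~(1). Moreover, a positive integral multiple of $\zeta$ lies in $\Lambda+\ZZ^N$. Hence $a$ is a rational linear combination of $1,b_1,\ldots,b_p$. For finite $I$, the $b_j$ lie in $I\cup\{1\}$, which proves~(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
By Theorem~\ref{thm:main} for $I=\{0\}$, the set $\mathcal M$ misses an interval $(1-\delta,1)$ with $0<\delta<1$. A non-canonical variety either has a divisor of negative log discrepancy, or it is log canonical with a minimal log discrepancy less than one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ci}]
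In the proof of Theorem~\ref{thm:main}, the torus action serves only to provide linear models. For threefolds, the terminalization in Construction~\ref{constr:cover} is a local complete intersection, so Proposition~\ref{prop:lci} provides them.

For a Mori dream space as in the statement, use a small $\QQ$-factorialization in place of the dlt modification. It has the same Cox ring and is a geometric quotient of its characteristic space. Taking slices as in the proof of Proposition~\ref{prop:hyp}, we cover it by finite quotients $W/G$ of local complete intersections. Here $W\to W/G$ is \'etale in codimension one, and every Weil divisor pulls back to the divisor of a $G$-homogeneous function. We use $W$ in place of $\widehat U$ and apply Proposition~\ref{prop:lci}. General arrangement varieties have complete intersection Cox rings by~\cite{HHW}.
\end{proof}

\end{document}
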